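\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\ra}{\rightarrow}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\Pv}{\mathbf P}
\newcommand{\Ev}{\mathbf E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Slowdowns of multidimensional excited random walks]{Sharp slowdown asymptotics and large deviations for multidimensional excited random walks}
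\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the probability that an excited random walk on $\Z^d$, $d\geq 2$, travels more slowly than its limiting speed $v_0$. For $0\leq v<v_0$ we prove that
\[
-\log P(X_n\cdot e_1\leq vn)\sim\kappa\,\big((1-v/v_0)n\big)^{\frac{d-1}{d+1}}(\log n)^{\frac{2}{d+1}},
\]
where $\kappa$ is an explicit function of $d$ and of the expected total excitation per site. This holds for the walk of Benjamini and Wilson and, under both the averaged and the quenched law, for bounded i.i.d.\ stacks of non-negative cookies. We obtain a full large deviation principle on this scale, and the exact logarithmic asymptotics of the return probability and of the tails of the regeneration times. We also show that a walk conditioned to make no progress spends its time in a region whose cross-sections are balls of a deterministic radius.
\end{abstract}

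\maketitle

\section{Introduction}

This paper concerns the probability that an excited random walk on $\Z^d$, $d\geq 2$, is atypically slow. A \emph{cookie environment} is a family $\w=\{\w_x(j)\}_{x\in\Z^d,\,j\geq 1}$ of numbers in $[0,1]$. Given $\w$, the walk starts at $X_0=0$. On its $j$-th visit to a site $x$ it eats the $j$-th cookie there and jumps to
\[
x+e_1\ \text{ with probability }\frac{\w_x(j)}{d},\qquad x-e_1\ \text{ with probability }\frac{1-\w_x(j)}{d},
\]
and to each of the other neighbors of $x$ with probability $1/(2d)$. This defines the \emph{quenched} law $P_\w$. If $\w$ has distribution $\Pv$, the \emph{averaged} law is $P(\cdot)=\Ev[P_\w(\cdot)]$. We write
\[
Y_n=X_n\cdot e_1,\qquad \delta_x=\sum_{j\geq 1}(2\w_x(j)-1),\qquad \delta=\Ev[\delta_0].
\]
The following assumptions are in force throughout.

\begin{asm}
There is an integer $M$ such that $\w_x(j)=1/2$ for all $x$ and all $j>M$.
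\end{asm}
\begin{asm}
The stacks $\{\w_x(\cdot)\}_{x\in\Z^d}$ are i.i.d.\ under $\Pv$.
\end{asm}
\begin{asm}
We have $\w_x(j)\geq 1/2$ for all $x$ and $j$, and $\delta>0$.
\end{asm}

No ellipticity is required. The original model of Benjamini and Wilson \cite{BW} has $M=1$ and $\w_x(1)=p\in(1/2,1]$, so that $\delta=2p-1$. They proved that this walk is transient for $d\geq 2$ and ballistic for $d\geq 4$, and Kozma \cite{K3,K2} proved ballisticity for $d=3$ and $d=2$. Zerner \cite{Z} extended transience to random cookie environments. See \cite{KZ} for a survey.

The limit theorems for the walk rest on its \emph{regeneration times} $\tau_1<\tau_2<\cdots$. These are the times $k\geq 1$ such that $Y_i<Y_k\leq Y_j$ whenever $i<k\leq j$. For the Benjamini--Wilson walk, B\'erard and Ram\'irez \cite{BR} proved that
\be\label{BRbound}
P(\tau_1\geq n)\leq\exp\big(-n^{1/19+o(1)}\big),
\ee
and noted that the exponent can be improved when $d\geq 3$. They deduced a central limit theorem and the law of large numbers
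\be\label{LLN}
X_n/n\ra v_0e_1\quad P\text{-a.s.},\qquad\text{with }v_0>0.
\ee
Menshikov, Popov, Ram\'irez and Vachkovskaia \cite{MPRV} proved a bound like \eqref{BRbound}, with an unspecified exponent, for a much larger class of once-excited walks. Under our assumptions \eqref{LLN} follows in the same way from the estimates in Section \ref{regsec}.

Rassoul-Agha \cite{RA} proved a large deviation principle with speed $n$ that applies to some excited random walks, but slowdowns are not exponentially unlikely and are invisible at that speed. For $d=1$ they were analyzed by Peterson \cite{P}, who showed that $P(X_n<vn)=n^{1-\delta/2+o(1)}$ when $\delta>2$ and $0<v<v_0$. His proof uses a branching process that exists only in one dimension. For $d\geq 2$, to our knowledge, not even the power of $n$ in the exponent had been identified.

\subsection{Main Results}
Set
\[
\gamma=\frac{d-1}{d+1},\qquad a_n=n^{\gamma}(\log n)^{1-\gamma},\qquad s_n=\Big(\frac{n}{\log n}\Big)^{\frac1{d+1}},\qquad \alpha=\frac{\delta}{d(d+1)},
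\]
so that $a_n=n/s_n^2=s_n^{d-1}\log n$. Let $\lambda$ be the principal Dirichlet eigenvalue of $-\sum_i\partial_i^2$ in a ball of unit volume in $\R^{d-1}$, and define
\be\label{kappa}
\kappa=\min_{V>0}\Big\{\alpha V+\frac{\lambda}{2d}V^{-\frac2{d-1}}\Big\}
=\frac{d+1}{2d}\Big(\frac{\delta}{d+1}\Big)^{1-\gamma}\Big(\frac{\lambda}{d-1}\Big)^{\gamma}.
\ee
For instance, in the plane $\kappa a_n=\frac14(3\pi^2\delta^2\,n\log^2n)^{1/3}$.

\begin{thm}\label{slowthm}
For every $v\in[0,v_0)$,
\be\label{slow}
\lim_{n\ra\infty}\frac1{a_n}\log P(Y_n\leq vn)=-\kappa\Big(1-\frac v{v_0}\Big)^{\gamma}.
\ee
Moreover,
\be\label{return}
\lim_{n\ra\infty}\frac1{a_{2n}}\log P(X_{2n}=0)=-\kappa.
\ee
For $\Pv$-a.e.\ $\w$ the same limits hold with $P_\w$ in place of $P$.
\end{thm}

Slowdowns are the only deviations of the velocity that occur on this scale.

\begin{thm}\label{LDPthm}
Let $I(ve_1)=\kappa(1-v/v_0)^\gamma$ for $v\in[0,v_0]$, and let $I=\infty$ on the rest of $\R^d$. Then for every Borel set $B\subset\R^d$,
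\[
-\inf_{B^\circ}I\leq\liminf_{n\ra\infty}\frac{\log P(X_n/n\in B)}{a_n}\leq\limsup_{n\ra\infty}\frac{\log P(X_n/n\in B)}{a_n}\leq-\inf_{\overline B}I.
\]
For $\Pv$-a.e.\ $\w$ the same holds with $P_\w$ in place of $P$.
\end{thm}

Our third result is the sharp form of \eqref{BRbound}.

\begin{thm}\label{regthm}
We have
\[
\lim_{n\ra\infty}\frac1{a_n}\log P(\tau_1>n)=\lim_{n\ra\infty}\frac1{a_n}\log P(\tau_2-\tau_1>n)=-\kappa.
\]
\end{thm}

\begin{ex}\label{tubeex}
Here is an informal explanation of \eqref{kappa}. The obvious way to be slow is to force the walk to eat all the cookies in a box of side $n^{1/(d+2)}$ and then keep it there. This has probability $\exp(-Cn^{d/(d+2)})$. It is much cheaper to confine the walk to a tube parallel to $e_1$ and let it eat the cookies as it finds them. Suppose that the cross-section is a ball of volume $Vs_n^{d-1}$ and that the length $H$ is slightly larger than $s_n$. The confinement contributes $\frac{\lambda}{2d}V^{-2/(d-1)}a_n$ to the exponent. A stack at distance $k$ from the right end pushes the walk towards that end and contributes about $\delta/(dk)$. Each line of the tube therefore contributes $\frac\delta d\log H\sim\alpha\log n$, and all the lines together contribute $\alpha Va_n$. For $d=1$ the cost $n^{-\alpha}$ of one line is the factor $n^{-\delta/2}$ in Peterson's theorem.
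\end{ex}

The cross-sections of this tube can be seen in the conditioned walk. Let $V_*$ be the minimizer in \eqref{kappa}. Let $\varphi\geq 0$ be the principal Dirichlet eigenfunction of the centered ball of volume $V_*$ in $\R^{d-1}$, extended by zero and normalized by $\int\varphi^2=1$. For $h\in\ell^2(\Z^{d-1})$ put
\[
\dist_n(h)=\inf\big\{\|h-c\,\varphi((\cdot-y)/s_n)\|_2:\ c\geq 0,\ y\in\R^{d-1}\big\}.
\]
Let $\ell_n(x)=\#\{0\leq k<n:X_k=x\}$ be the local time, and let
\[
\Sigma_n=\frac1n\sum_{k\in\Z}\dist_n\Big(\sqrt{\ell_n(k,\cdot)}\Big)^2\in[0,1].
\]
When $\Sigma_n$ is small, most of the time is spent in hyperplanes $\{x_1=k\}$ on which the local time is close to a multiple of a translate of $\varphi^2(\cdot/s_n)$.

\begin{thm}\label{shapethm}
For every $\nu>0$ there is a $c>0$ such that $P(\Sigma_n\geq\nu\mid Y_n\leq 0)\leq e^{-ca_n}$ for all large $n$. The same holds conditionally on $X_n=0$ for even $n$, and with $P_\w$ in place of $P$ for $\Pv$-a.e.\ $\w$.
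\end{thm}

\begin{rem}
Theorem \ref{shapethm} makes no claim about the length of the tube or about the alignment of distant cross-sections. We also do not treat negative cookies, or cookies that bias the other coordinates.
\end{rem}

\subsection{Comparison with other trapping problems}
Simple random walk penalized by its range has the Donsker--Varadhan rate $n^{d/(d+2)}$ \cite{DV79}, and the optimal region is a $d$-dimensional ball (see \cite{Bo,S91} for localization in the plane). The same rate governs averaged slowdowns of random walks in random environments with neutral pockets, while quenched slowdowns in that model are far less likely \cite{S99}. An excited random walk builds its own trap, which is why its quenched and averaged asymptotics agree. The price of the trap is determined by its projection along $e_1$ rather than by its volume, which is why \eqref{kappa} is a variational problem in dimension $d-1$.

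The length scale $n^{1/(d+1)}$ also appears in recent work on self-attracting walks. It is the scale of the limit shapes of centrally excited walks \cite{BNPS}. Bou-Rabee and Peres \cite{BP} showed that once-reinforced random walk visits fewer than $cn^{d/(d+1)}$ sites with probability at most $\exp(-cn^{\gamma})$. A one-sided bound of this kind has the right power of $n$ for our problem, but it does not detect the logarithm or the constant.

\subsection{Outline}
Section \ref{trapsec} makes Example \ref{tubeex} rigorous, and Section \ref{FKsec} treats the variational problem. The main step is the upper bound for walks with a small range in Section \ref{rangesec}. As in Donsker and Varadhan \cite{DV75}, it comes from exponential supermartingales indexed by test functions. The difficulty is that the logarithm is produced in a thin layer at the boundary of the range, by local times of all polynomial orders, so the test function must follow the random local times on all these scales. We show that it can be built from the potential of very few integer point charges, which makes a union bound possible. Section \ref{regsec} proves Theorem \ref{regthm}, and Section \ref{slowsec} proves the other three theorems.

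\section{Building a trap}\label{trapsec}

Throughout, $n$ is large and $C,c$ are positive constants that do not depend on $n$. We write $\|\cdot\|$ for the $\ell^2$ or $L^2$ norm. For $f:\Z^d\ra\R$ let
\begin{align*}
\Delta f(x)&=\frac1{2d}\sum_{y\sim x}(f(y)-f(x)), & Df(x)&=\frac{f(x+e_1)-f(x-e_1)}{2d},\\
\Gamma f(x)&=\frac1{2d}\sum_{y\sim x}(f(y)-f(x))^2, & \cE(f)&=\frac1{2d}\sum_{\{x,y\}}(f(x)-f(y))^2,
\end{align*}
where the last sum is over unoriented edges. Thus $\sum_x\Gamma f(x)=2\cE(f)$. The same formulas, with the same factor $1/(2d)$, define $\Delta'$ and $\cE'$ on $\Z^{d-1}$. Let $\cF_k=\sigma(X_0,\ldots,X_k)$, and let $b_k=2\w_{X_k}(\ell_{k+1}(X_k))-1\in[0,1]$ be the strength of the cookie eaten at time $k$. Then
\be\label{gen}
E_\w[f(X_{k+1})\mid\cF_k]=f(X_k)+\Delta f(X_k)+b_kDf(X_k).
\ee

A \emph{clearing move} is the sequence of $2M$ steps $e_2,-e_2,\ldots,e_2,-e_2$. Whatever the past and the environment, it has probability $(2d)^{-2M}$. Made from $x$, it removes all cookies at $x$ and $x+e_2$. To \emph{steer} the walk along a path of length $k$ means to make it follow that path with a clearing move before each step. This has conditional probability $(2d)^{-(2M+1)k}$.

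Let $H=H_n=\lceil s_n\sqrt{\log n}\,\rceil$. Note that $H=o(a_n)$.

\begin{lem}\label{traplem}
For $\Pv$-a.e.\ $\w$, uniformly in $k\leq n^2$ and in the path up to time $k$,
\[
P_\w\big(\|X_{k+i}-X_k\|_\infty<H\text{ for all }i\leq n\mid\cF_k\big)\geq e^{-(\kappa+o(1))a_n}.
\]
\end{lem}

\begin{proof}
Let $A=\{y\in\Z^{d-1}:\varphi(y/s_n)>0\}$, so that $|A|\sim V_*s_n^{d-1}$. Let $h>0$ be the principal Dirichlet eigenfunction of $-\Delta'$ on $A$, and translate $A$ so that $h$ is maximal at $0$. Define
\[
Q=\{|x_1|<H\}\times A,\qquad \phi(x_1,y)=\cos\Big(\frac{\pi x_1}{2H}\Big)h(y)\ \text{ on }Q,
\]
and $\phi=0$ off $Q$. Then $Q\subset\{\|x\|_\infty<H\}$, and $-\Delta\phi=\lambda_n\phi$ on $Q$ for some $\lambda_n>0$. Using $\varphi(\cdot/s_n)$ in the Rayleigh quotient for $h$, and $H/s_n\ra\infty$, we get
\be\label{eig}
n\lambda_n\leq\Big(\frac{\lambda}{2d}V_*^{-\frac2{d-1}}+o(1)\Big)a_n.
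\ee
Since $\cot\theta\leq 1/\theta$ on $(0,\pi)$, for $x\in Q$ we have
\[
\frac{D\phi}{\phi}(x)=-\frac1d\sin\Big(\frac\pi{2H}\Big)\cot\Big(\frac{\pi(H-x_1)}{2H}\Big)\geq-\frac1{d(H-x_1)}.
\]
Let $\tilde X_i=X_{k+i}-X_k$, and when $\tilde X_i\in Q$ let
\[
y_i=\lambda_n+\frac{b_{k+i}}{d(H-\tilde X_i\cdot e_1)}\leq\frac34.
\]
By \eqref{gen}, $\phi(\tilde X_i)\one\{\tilde X_0,\ldots,\tilde X_i\in Q\}\prod_{j<i}(1-y_j)^{-1}$ is a submartingale, and it starts at $\max\phi$. Hence the conditional probability that $\tilde X$ stays in $Q$ for $n$ steps is at least the minimum of $\prod_{i<n}(1-y_i)$ over paths that do so.

Each cookie is eaten at most once, and $-\log(1-y)\leq y+Cy^2$ on $[0,3/4]$. So along any such path
\[
-\sum_{i<n}\log(1-y_i)\leq n\lambda_n(1+C\lambda_n)+\sum_{x\in Q}\Big(\frac{\delta_{X_k+x}}{d(H-x_1)}+\frac{C}{(H-x_1)^2}\Big).
\]
By Hoeffding's inequality and the Borel--Cantelli lemma, for a.e.\ $\w$ we have $\sum_{y\in A}\delta_{z+(0,y)}\leq(\delta+o(1))|A|$ uniformly in $\|z\|_\infty\leq 2n^2$. The sum over $Q$ is therefore at most
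\[
(\delta/d+o(1))|A|\log H=(\alpha V_*+o(1))a_n.
\]
Together with \eqref{eig} and \eqref{kappa}, this proves the lemma.
\end{proof}

\section{A Faber--Krahn inequality for cross-sections}\label{FKsec}

In this section $m=d-1$. The Faber--Krahn inequality states that if $0\leq g\in H^1(\R^m)$ and $V=|\{g>0\}|\in(0,\infty)$, then $\|\nabla g\|^2\geq\lambda V^{-2/m}\|g\|^2$. Equality holds only if $g$ is a principal eigenfunction of a ball (see \cite{BZ} for the equality case of the underlying rearrangement inequality). Optimizing over $V$ gives
\be\label{FK}
\cI(g):=\frac1{2d}\|\nabla g\|^2+\alpha|\{g>0\}|\geq\kappa\|g\|^{2\gamma}.
\ee
When $\|g\|=1$, equality holds only for translates of $\varphi$. The next lemma is a standard application of concentration-compactness.

\begin{lem}\label{cclem}
If $g_i\geq 0$, $\|g_i\|\ra 1$ and $\cI(g_i)\ra\kappa$, then along a subsequence suitable translates of $g_i$ converge to $\varphi$ in $L^2$.
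\end{lem}

\begin{proof}
The $g_i$ are bounded in $H^1$ and the sets $\{g_i>0\}$ have bounded measure. By H\"older's inequality, $g_i$ does not tend to $0$ in any $L^q$ with $q>2$. By Lions' lemma \cite[Lemma I.1]{L}, $\sup_y\int_{|x-y|<1}g_i^2\,dx$ then does not tend to $0$. After translating and passing to a subsequence, $g_i\ra g$ weakly in $H^1$ and a.e., with $a=\|g\|^2\in(0,1]$ and $|\{g>0\}|<\infty$.

Fix $\rho>0$ and let $r_i=(g_i-g-\rho)_+$. Weak convergence gives $\|\nabla g_i\|^2\geq\|\nabla g\|^2+\|\nabla r_i\|^2-o(1)$. Convergence a.e.\ shows that $\{g>0,\,g_i=0\}$ and $\{g>0,\,r_i>0\}$ have measure tending to $0$. Hence $\cI(g_i)\geq\cI(g)+\cI(r_i)-o(1)$. Also $\|g_i-g\|^2\ra 1-a$, and $\|(g-g_i)_+\|\ra 0$ by dominated convergence, so $\liminf\|r_i\|\geq\sqrt{1-a}-C\rho$. Using \eqref{FK} and letting $\rho\ra 0$, we obtain
\[
\kappa\geq\cI(g)+\kappa(1-a)^\gamma\geq\kappa\big(a^\gamma+(1-a)^\gamma\big).
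\]
Since $\gamma<1$, this forces $a=1$ and $\cI(g)=\kappa$.
\end{proof}

For finitely supported $h:\Z^m\ra[0,\infty)$ and finite $A\subset\Z^m$, define
\[
\cJ_n(h,A)=s_n^2\,\cE'(h)+\alpha s_n^{-m}|A|\,\|h\|^2+(\log n)\|h\one_{A^c}\|^2.
\]

\begin{lem}\label{slicelem}
Uniformly in $h$ and $A$, we have $\cJ_n(h,A)\geq(\kappa-o(1))\|h\|^2$. For every $\nu>0$ there is a $c_\nu>0$ such that, for large $n$, $\cJ_n(h,A)\geq(\kappa+c_\nu)\|h\|^2$ whenever $\dist_n(h)^2\geq\nu\|h\|^2$.
\end{lem}

\begin{proof}
Suppose that along some subsequence $\|h_n\|=1$ and $\limsup\cJ_n(h_n,A_n)\leq\kappa$. It suffices to show that $\cJ_n(h_n,A_n)\ra\kappa$, and that $\dist_n(h_n)\ra 0$ along a further subsequence.

Write $s=s_n$. Let $\hat h(\xi)=s^{m/2}h_n(\lfloor s\xi\rfloor)$ and $\hat A=\{\xi\in\R^m:\lfloor s\xi\rfloor\in A_n\}$. Then $\|\hat h\|=1$ and $|\hat A|=s^{-m}|A_n|\leq C$. Let $\tilde h$ be the convolution of $\hat h$ with the uniform distribution on $[0,1/s]^m$. Jensen's inequality gives
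\[
\tfrac1{2d}\|\nabla\tilde h\|^2\leq s^2\cE'(h_n),\qquad\|\tilde h-\hat h\|^2\leq C\cE'(h_n)\ra 0.
\]
Since $\|h_n\one_{A_n^c}\|\ra 0$, there are positive $\rho_n\ra 0$ with $\int_{\hat A^c}\tilde h^2\leq\rho_n^4$. The function $g_n=(\tilde h-\rho_n)_+$ satisfies
\[
|\{g_n>0\}|\leq|\hat A|+\rho_n^2,\qquad\|g_n-\tilde h\|^2\leq\rho_n^2|\hat A|+\rho_n^4.
\]
Thus $\|g_n-\hat h\|\ra 0$ and $\cI(g_n)\leq\cJ_n(h_n,A_n)+o(1)$. The first claim follows from \eqref{FK}. The second follows from Lemma \ref{cclem}, because $\varphi$ is Lipschitz with compact support.
\end{proof}

Put $\kappa_0=\kappa$, and $\kappa_\nu=\kappa+\frac\nu2c_{\nu/3}$ for $\nu>0$. From now on we write
\[
L=n^{1/(d+1)}.
\]
In the next lemma all objects other than $\e$ and $\nu$ may depend on $n$.

\begin{lem}\label{tubelem}
Fix $\e\in(0,1)$ and $\nu\geq 0$, and let $w=L^{1-\e}$. Let $\pi$ be a probability distribution on $\Z\cap[-2w,2w]$. Let $p\geq 0$ be supported in a finite set $W\subset\Z^d$, with
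\[
\|p\|^2=(1+o(1))n,\qquad\sum_k\dist_n(p(k,\cdot))^2\geq(\nu-o(1))n.
\]
Let $N=\max_{z\in\Z}\sum_{x\in W}\pi(x_1-z)$. Then
\[
\cE(p)+\alpha N\log n\geq(\kappa_\nu-o(1))a_n.
\]
\end{lem}

\begin{proof}
We may assume that $\cE(p)\leq\kappa_\nu a_n$, and then $w^2\cE(p)=o(n/\log n)$. Let $p_k=p(k,\cdot)$, $W_k=\{y:(k,y)\in W\}$ and $\bar p_z=\sum_k\pi(k-z)p_k$. Since $\sum_z\|p_{z+i}-p_z\|^2\leq 2d\,i^2\cE(p)$, Jensen's inequality gives
\be\label{avg}
\sum_z\|\bar p_z-p_z\|^2+\sum_{z,k}\pi(k-z)\|\bar p_z-p_k\|^2\leq Cw^2\cE(p)=o(n/\log n).
\ee
It also gives $\sum_z\cE'(\bar p_z)\leq\cE(p)$ and $\sum_z\|\bar p_z\|^2\leq\|p\|^2$. As $p_k$ vanishes off $W_k$, we have $\|\bar p_z\one_{W_k^c}\|\leq\|\bar p_z-p_k\|$. Therefore
\[
\sum_{z,k}\pi(k-z)\cJ_n(\bar p_z,W_k)\leq s_n^2\cE(p)+\alpha s_n^{-m}N\|p\|^2+o(n).
\]
By \eqref{avg}, $\sum_z\|\bar p_z\|^2=(1+o(1))n$ and $\sum_z\dist_n(\bar p_z)^2\geq(\nu-o(1))n$. Since $\dist_n(h)\leq\|h\|$, those $z$ with $\dist_n(\bar p_z)^2\geq\frac\nu3\|\bar p_z\|^2$ contribute at least $\nu n/2$ to $\sum_z\|\bar p_z\|^2$. By Lemma \ref{slicelem}, the left side of the last display is at least $(\kappa_\nu-o(1))n$. Now divide by $s_n^2$ and use $n/s_n^{d+1}=\log n$.
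\end{proof}

\section{Large deviations for the range}\label{rangesec}

Let $\cR_n=\{X_0,\ldots,X_{n-1}\}$ and $r_n=L^d(\log n)^3$. All our upper bounds come from the following estimate.

\begin{thm}\label{rangethm}
For every $\nu\geq 0$,
\[
P(|\cR_n|\leq r_n,\ \Sigma_n\geq\nu)\leq e^{-(\kappa_\nu-o(1))a_n}.
\]
\end{thm}

Fix $\e\in(0,1/10)$. We use the parameters
\[
w=L^{1-\e},\qquad\zeta=\frac{\log n}{w},\qquad K=L^{\frac12-2\e},\qquad t_j=8^jL^{2\e},\qquad\eta_j=8^jL^{\e},
\]
where $0\leq j\leq J=2\lceil\sqrt{\log n}\,\rceil$. Since $8^J=n^{o(1)}$, we have $4\eta_j\leq t_j\leq K/2$ for all such $j$.

\subsection{A sparse approximation of the local times}
Let $\Lambda=[-n,n]^d\cap\Z^d$ and let $G$ be the Green function of simple random walk killed on leaving $\Lambda$. Thus for $\mu:\Lambda\ra\R$, the function $G\mu$ vanishes off $\Lambda$ and satisfies $-\Delta G\mu=\mu$ on $\Lambda$. The matrix $G$ is positive definite, and $G(x,x)\leq C\log n$ because $d\geq 2$.

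The next lemma is an integer version of $\ell^1$-penalized least squares \cite{T}. The idea of describing a heavily visited region by a number of points comparable to its capacity appears, in a different form, in the work of Asselah and Schapira \cite{AS}.

\begin{lem}\label{sparselem}
Let $\psi\geq 0$ be supported in $\Lambda$ with $\|\psi\|^2=n$. There are $j\in\{1,\ldots,J\}$ and $\mu:\Lambda\ra\Z$ such that, with $t=t_j$, $\eta=\eta_j$ and $u=t+G\mu$,
\begin{gather}
|u-\psi\vee t|\leq 2\eta\ \text{ on }\Z^d,\qquad\mu\cdot(\psi\vee t-u)\geq 0\ \text{ on }\Lambda,\label{close}\\
\cE(u)+\eta\|\mu\|_1\leq n^{o(1)}\big(1+\cE(u\vee 4t)\big),\label{cheap}
\end{gather}
where the $o(1)$ does not depend on $\psi$.
\end{lem}

\begin{proof}
For $0\leq j\leq J$ let $\psi_j=\psi\vee t_j$. Let $\mu_j$ maximize
\[
2\langle\mu,\psi_j-t_j\rangle-\langle\mu,G\mu\rangle-2\eta_j\|\mu\|_1
\]
over $\mu\in\Z^\Lambda$, and put $u_j=t_j+G\mu_j$. Adding $\sigma=\pm1$ to $\mu_j(x)$ cannot increase this expression, so
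\[
2\sigma(\psi_j-u_j)(x)\leq G(x,x)+2\eta_j\big(|\mu_j(x)+\sigma|-|\mu_j(x)|\big).
\]
Recall that $G(x,x)\leq\eta_j$. Using both signs, and then $\sigma=-\operatorname{sgn}\mu_j(x)$, we find
\be\label{KKT}
|\psi_j-u_j|\leq 2\eta_j,\qquad\mu_j\cdot(\psi_j-u_j)\geq\tfrac12\eta_j|\mu_j|.
\ee
Off $\Lambda$ we have $u_j=\psi_j=t_j$. So \eqref{close} holds for every $j$.

Suppose that $g=t_j$ off $\Lambda$ and $|g-\psi_j|\leq\eta_j/4$. Convexity of $\cE$ and \eqref{KKT} give
\[
\cE(g)\geq\cE(u_j)+2\langle\mu_j,g-u_j\rangle\geq\cE(u_j)+\tfrac12\eta_j\|\mu_j\|_1.
\]
For $j=0$ we take $g=\psi_0$ and get $\cE(u_0)\leq\cE(\psi)\leq n$. For $j\geq 1$ we may take $g=u_{j-1}\vee t_j$, since $2\eta_{j-1}=\eta_j/4$. This gives
\be\label{chain}
\cE(u_j)+\tfrac12\eta_j\|\mu_j\|_1\leq\cE(u_{j-1}\vee t_j)\leq\cE(u_{j-1}).
\ee
The product of the ratios $(1+\cE(u_{j-1}))/(1+\cE(u_{j+1}))$ over odd $j<J$ is at most $1+n$. One of them is therefore at most $(1+n)^{2/J}=n^{o(1)}$. For this $j$, \eqref{cheap} follows from \eqref{chain} and from $\cE(u_{j+1})\leq\cE(u_j\vee 8t_j)\leq\cE(u_j\vee 4t_j)$.
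\end{proof}

\subsection{The test functions}
Fix a smooth function $\theta$ on $(0,\infty)$ with $\theta=0$ on $(0,2]$, $0\leq a\theta'(a)\leq 1$ for all $a$, and $a\theta'(a)=1$ for $a\geq 4$. Fix also a smooth non-decreasing function $\chi_*$ on $\R$, equal to $-1$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$.

A \emph{datum} is a triple $(j,\mu,z)$ with $1\leq j\leq J$, $\mu\in\Z^\Lambda$ and $z\in\Z\cap[-2n,2n]$, such that $u=t_j+G\mu$ satisfies $t_j/2\leq u\leq n$. Given a datum, write $t=t_j$ and $\eta=\eta_j$, and define
\[
F(a)=\theta(a/t),\qquad\Theta(a)=\theta(a/t)-\theta(a/K),\qquad\chi(x)=(1-\e)\chi_*\Big(\frac{x_1-z}{w}\Big).
\]
Then $0\leq a\Theta'(a)\leq aF'(a)\leq 1$. Both $F$ and $\Theta$ vanish on $(0,2t]$, and $\Theta$ equals $\Theta_\infty:=\log(K/t)\leq\log n$ on $[4K,\infty)$. Our test function is $\phi=e^f$, where
\[
f(x)=\Psi_x(u(x)),\qquad\Psi_x(a)=F(a)+\chi(x)\big(\Theta(a)-\Theta_\infty\big).
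\]
We will choose $u$ close to $\sqrt{\ell_n}$. Where $u\geq 4K$ the function $\phi$ is a multiple of $u$, which is the Donsker--Varadhan choice. For $4t\leq u\leq 2K$ it is proportional to $u^{\e}$ far to the left of the hyperplane $\{x_1=z\}$, and to $u^{2-\e}$ far to the right. This asymmetry will produce a gain of nearly $\alpha\log n$ for each line of heavily visited sites that crosses the hyperplane.

Let $q_x(a)=a\Psi_x'(a)$. The definitions give
\be\label{qbound}
|q_x(a)-1|\leq\e\one_{\{a<4t\}}+(1-\e)\one_{\{a<4K\}},\qquad|a^2\Psi_x''(a)|\leq C.
\ee
In particular $0\leq q_x\leq 2$. We split $f=f_0+f_1$, where
\[
f_0=-\Theta_\infty\chi,\qquad f_1=F(u)+\chi\,\Theta(u).
\]
Then $0\leq f_1\leq 2\log_+(u/2t)$, so $f_1$ is supported in the finite set
\[
W=\{x:u(x)>2t\}.
\]
The increments of $f_0$ along edges are $O(\zeta)$, and $\Delta f_0=O(\zeta^2)$.

Let $\beta(x)=\sum_{i\leq\ell_n(x)}(2\w_x(i)-1)\in[0,\delta_x]$ be the total strength of the cookies eaten at $x$ before time $n$. Let $U=\Theta_\infty\one_WD\chi-Df_1$, a finitely supported function that depends only on the datum. Define
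\[
S'=-\sum_x\ell_n(x)\frac{\Delta\phi}{\phi}(x),\qquad
S''=-\sum_x\beta(x)\frac{D\phi}{\phi}(x)-\sum_x(\delta_x-\delta)U(x)-M^2\|U\|^2.
\]

\begin{lem}\label{unionlem}
The sum $\Xi=\sum\exp(S'+S''-\|\mu\|_1\log|\Lambda|)$, taken over all data, satisfies $E[\Xi]\leq n^5$.
\end{lem}

\begin{proof}
Fix a datum and let $y_k=(\Delta\phi+b_kD\phi)(X_k)/\phi(X_k)$. By \eqref{gen} and $1+y\leq e^y$, the process $\phi(X_k)\exp(-\sum_{i<k}y_i)$ is a $P_\w$-supermartingale. Since $-\log n\leq f\leq 2\log n$, we get $E_\w[\exp(-\sum_{i<n}y_i)]\leq n^3$ for every $\w$. By Hoeffding's lemma,
\[
\Ev\Big[\exp\Big(-\sum_x(\delta_x-\delta)U(x)-M^2\|U\|^2\Big)\Big]\leq 1.
\]
Hence $E[e^{S'+S''}]\leq n^3$. There are $J(4n+1)$ choices of $(j,z)$, and
\[
\sum_{\mu\in\Z^\Lambda}|\Lambda|^{-\|\mu\|_1}=\Big(1+\frac2{|\Lambda|-1}\Big)^{|\Lambda|}\leq C.\qedhere
\]
\end{proof}

We need a discrete chain rule that remains valid when $u$ has large jumps.

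\begin{lem}\label{chainlem}
For every datum and every $x\in\Z^d$,
\begin{align}
\Big|\frac{\Delta\phi}{\phi}(x)-q_x(u(x))\frac{\Delta u(x)}{u(x)}\Big|&\leq C\Big(\frac{\Gamma u(x)}{u(x)^2}+\zeta^2\Big),\label{chain1}\\
\Big|\frac{D\phi}{\phi}(x)-Df(x)\Big|+(Df(x))^2&\leq C\Big(\frac{\Gamma u(x)}{t^2}+\zeta^2\Big).\label{chain2}
\end{align}
\end{lem}

\begin{proof}
Let $y\sim x$, $a=u(x)$, $b=u(y)$ and $\rho=(b-a)/a$. Write $f(y)-f(x)=\sigma+\sigma'$, where
\[
\sigma=\Psi_x(b)-\Psi_x(a),\qquad\sigma'=(\chi(y)-\chi(x))(\Theta(b)-\Theta_\infty)=O(\zeta).
\]
We have $|e^\sigma-1-q_x(a)\rho|\leq C\rho^2$. For $|\rho|\leq 1/2$ this follows from Taylor's formula and \eqref{qbound}, and otherwise from $e^\sigma\leq(1+|\rho|)^2$. Considering the same two cases gives $|\Theta(b)-\Theta(a)|\leq C|\rho|\log n$. Now expand
\[
e^{\sigma+\sigma'}-1=(e^\sigma-1)+\sigma'+(e^\sigma-1)(e^{\sigma'}-1)+(e^{\sigma'}-1-\sigma').
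\]
The preceding bounds show that this equals
\[
q_x(a)\rho+(\chi(y)-\chi(x))(\Theta(a)-\Theta_\infty)+O(\rho^2+\zeta^2).
\]
Averaging over $y$ and using $\Theta_\infty\Delta\chi=O(\zeta^2)$ proves \eqref{chain1}.

For \eqref{chain2}, note that $|\sigma|\leq 2|\log(b/a)|\leq 4|b-a|/t$. This bounds $(Df)^2$. It also bounds $e^{\sigma+\sigma'}-1-(\sigma+\sigma')$ when $\sigma\leq 1$. When $\sigma>1$ we have $b/a>\sqrt e$, so that $e^{\sigma+\sigma'}\leq C\rho^2\leq C(b-a)^2/t^2$.
\end{proof}

\subsection{Two deterministic estimates}
In this subsection we fix an environment and a path with $|\cR_n|\leq r_n$. We apply Lemma \ref{sparselem} to $\psi=\sqrt{\ell_n}$ to obtain $j$ and $\mu$. By \eqref{close}, $(j,\mu,z)$ is a datum for every integer $z$ with $|z|\leq 2n$. Also by \eqref{close},
\be\label{onW}
\psi>t\quad\text{and}\quad|\psi-u|\leq 2\eta\qquad\text{on }W.
\ee
In particular $W\subset\cR_n$. We write $\Err$ for any quantity bounded in absolute value by
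\[
L^{-\e+o(1)}\big(\cE(u)+L^{d-1}\big),
\]
uniformly in the environment, the path and $z$. We have $\eta/t=L^{-\e}$, $\zeta^2K^2r_n=L^{d-1-2\e+o(1)}$ and $\zeta^2\eta\sqrt{nr_n}=L^{d-3/2+3\e+o(1)}$. Hence each of
\be\label{errs}
\frac\eta t\,\cE(u),\qquad\frac{\cE(u)}{t^2},\qquad\zeta^2K^2r_n,\qquad\zeta K\sqrt{r_n\cE(u)},\qquad\zeta^2\eta\sqrt{nr_n}
\ee
is of the form $\Err$.

\begin{lem}\label{S1lem}
$S'\geq\e\,\cE(u\vee 4t)+(1-\e)\,\cE(u\vee 4K)-\Err$.
\end{lem}

\begin{proof}
Let $\bar u=u\vee 2t$, and let $Z$ be the set of sites within distance one of $\cR_n$. Then $|Z|\leq Cr_n$.

\emph{Step 1: replacing $\ell_n$ by $\bar u^2$.} Let $x\in W$. Then $\Delta u(x)=-\mu(x)$, so \eqref{close} and \eqref{onW} give $(\ell_n-u^2)\Delta u\leq 0$ at $x$. Moreover $|\ell_n-u^2|\leq C\eta u$ and $u\leq 2\psi$ there. Since $q_x\geq 0$, \eqref{chain1} yields
\[
(\ell_n-\bar u^2)\frac{\Delta\phi}{\phi}\leq C\frac\eta t\,\Gamma u+C\zeta^2\eta\psi\qquad\text{on }W.
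\]
Now let $x\notin W$. Then $q_x(u(x))=0$. Also $f\geq f_0$ everywhere, with equality at $x$, so that $\Delta\phi/\phi\geq\Delta f\geq\Delta f_0$ at $x$. Thus at $x$,
\[
-C\zeta^2\leq\frac{\Delta\phi}{\phi}\leq C\Big(\frac{\Gamma u}{t^2}+\zeta^2\Big),\qquad-4t^2\leq\ell_n-\bar u^2\leq C\eta t,
\]
where the last bound uses $\psi\leq 2t+2\eta$. Hence
\[
(\ell_n-\bar u^2)\frac{\Delta\phi}{\phi}\leq C\frac\eta t\,\Gamma u+C\zeta^2t^2\qquad\text{off }W.
\]
Summing over $Z$, and using $\sum_x\psi(x)\leq\sqrt{nr_n}$ and \eqref{errs}, we obtain
\be\label{step1}
S'\geq-\sum_{x\in Z}\bar u(x)^2\frac{\Delta\phi}{\phi}(x)-\Err.
\ee

\emph{Step 2: edges leaving $Z$.} If $x\in Z$, $y\notin Z$ and $x\sim y$, then neither site is in $W$, so $\bar u=2t$ and $f=f_0$ at both. These edges contribute to the sum in \eqref{step1} the amount
\[
\frac{4t^2}{2d}\sum_{x\in Z}\ \sum_{y\sim x,\,y\notin Z}\big(f_0(y)-f_0(x)+O(\zeta^2)\big)=4t^2\sum_{x\in Z}\Delta f_0(x)+O(t^2\zeta^2r_n)=\Err.
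\]
Put $g=f-\log\bar u$. Pairing the two orientations of each remaining edge gives
\be\label{step2}
S'\geq\frac1{2d}\sum_{\{x,y\}\subset Z}\Big(\bar u(x)^2+\bar u(y)^2-2\bar u(x)\bar u(y)\cosh(g(x)-g(y))\Big)-\Err.
\ee

\emph{Step 3: a single edge.} Label the edge so that $a=\bar u(x)\geq b=\bar u(y)$. Let $c_1$ and $c_2$ be the points of $[b,a]$ nearest to $4t$ and to $4K$, respectively. Then
\[
a-c_1=u(x)\vee 4t-u(y)\vee 4t,\qquad a-c_2=u(x)\vee 4K-u(y)\vee 4K.
\]
Each $\Psi_x$ is constant on $(0,2t]$, so $f(x)=\Psi_x(a)$ and $f(y)=\Psi_y(b)$. Hence
\[
g(x)-g(y)=\int_b^a(q_y(\xi)-1)\frac{d\xi}\xi+(\chi(x)-\chi(y))(\Theta(a)-\Theta_\infty).
\]
By \eqref{qbound}, $|g(x)-g(y)|\leq\sigma+C\zeta\one_{\{a<4K\}}$, where
\[
\sigma=\e\log(c_1/b)+(1-\e)\log(c_2/b)\leq\log(a/b).
\]
For any $c\in[b,a]$,
\[
a^2+b^2-2ab\cosh\log(c/b)=(a-c)(a-b^2/c)\geq(a-c)^2.
\]
By convexity of $\cosh$, it follows that
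\[
a^2+b^2-2ab\cosh\sigma\geq\e(a-c_1)^2+(1-\e)(a-c_2)^2.
\]
Finally, $2ab\sinh\sigma\leq a^2-b^2$ and $2ab\cosh\sigma\leq 2a^2$. So when $a<4K$,
\[
2ab\big(\cosh(\sigma+C\zeta)-\cosh\sigma\big)\leq C\zeta K(a-b)+C\zeta^2K^2.
\]
By the Cauchy--Schwarz inequality and \eqref{errs}, the sum of the right side over the edges in $Z$ is $\Err$. Every edge along which $\bar u$ changes has an endpoint in $W$, and so lies in $Z$. The lemma now follows from \eqref{step2}.
\end{proof}

\begin{lem}\label{S2lem}
$S''\geq\delta\,\Theta_\infty\sum_{x\in W}D\chi(x)-\Err$.
\end{lem}

\begin{proof}
The function $\beta$ is bounded by $M$ and supported in $\cR_n$. By \eqref{chain2} and \eqref{errs},
\[
-\sum_x\beta\frac{D\phi}{\phi}=\Theta_\infty\sum_x\beta D\chi-\sum_x\beta Df_1+\Err.
\]
We have $\beta\geq 0$ and $D\chi\geq 0$, and $\beta(x)=\delta_x$ on $W$ by \eqref{onW}. So the first term on the right is at least $\Theta_\infty\sum_{x\in W}\delta_xD\chi(x)$.

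For the second term, suppose that $\beta(x)\neq\delta_x$. Then $\ell_n(x)<M$, so $u(x)\leq t+2\eta\leq 3t/2$. For $y\sim x$ this gives
\[
0\leq f_1(y)\leq 2\log_+\frac{u(y)}{2t}\leq C\frac{(u(y)-u(x))^2}{t^2}.
\]
Replacing $\beta(x)$ by $\delta_x$ therefore changes $\sum_x\beta Df_1$ by at most $C\cE(u)/t^2$. We have shown that
\[
-\sum_x\beta\frac{D\phi}{\phi}\geq\sum_x\delta_xU(x)-\Err.
\]
The function $U$ is supported on at most $Cr_n$ sites and $|U|\leq|Df|+C\zeta$, so $\|U\|^2=\Err$ by \eqref{chain2}. Thus $S''\geq\delta\sum_xU(x)-\Err$. Since $f_1$ has finite support, $\sum_xDf_1(x)=0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rangethm}]
Suppose that $|\cR_n|\leq r_n$ and $\Sigma_n\geq\nu$, and keep the notation above. We have $D\chi(x)=\frac{2(1-\e)}d\pi(x_1-z)$, where
\[
\pi(k)=\frac14\Big(\chi_*\Big(\frac{k+1}w\Big)-\chi_*\Big(\frac{k-1}w\Big)\Big)
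\]
is a probability distribution on $\Z\cap[-2w,2w]$. Choose $z$ to maximize $\sum_{x\in W}\pi(x_1-z)$, and call the maximum $N$. Since $W\subset\Lambda$, we may take $|z|\leq 2n$. As $2\Theta_\infty=(1-8\e-o(1))(\log n)/(d+1)$, Lemma \ref{S2lem} gives
\[
S''\geq(1-9\e)\alpha N\log n-\Err.
\]
By \eqref{cheap}, both $\Err$ and $\|\mu\|_1\log|\Lambda|$ are at most $L^{-\e+o(1)}(\cE(u\vee 4t)+L^{d-1})$. Up to $o(a_n)$ they are absorbed by the term $\e\,\cE(u\vee 4t)$ in Lemma \ref{S1lem}. With $p=(u-4K)_+$, we conclude that
\[
\log\Xi\geq S'+S''-\|\mu\|_1\log|\Lambda|\geq(1-9\e)\big(\cE(p)+\alpha N\log n\big)-o(a_n).
\]
The function $p$ is supported in $W\subset\cR_n$, and $\|p-\psi\|^2\leq CK^2r_n=o(n)$ by \eqref{close}. So Lemma \ref{tubelem} applies, and $\log\Xi\geq(1-9\e)\kappa_\nu a_n-o(a_n)$ uniformly on our event. Markov's inequality and Lemma \ref{unionlem} finish the proof, since $\e$ is arbitrary.
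\end{proof}

\section{Large deviations for regeneration times}\label{regsec}

We call a sequence of probabilities \emph{negligible} if it is $O(e^{-Ba_n})$ for every $B<\infty$. Note that $a_n\leq L^{d-1}\log n$. Let $m_n=L^d(\log n)^2$. The variables $Y_{k+1}-Y_k-b_k/d$ are martingale differences under $P_\w$. By the Azuma--Hoeffding inequality, for any deterministic $T\subset\{0,\ldots,n-1\}$ and any $y>0$,
\be\label{azuma}
P\Big(\sum_{k\in T}(Y_{k+1}-Y_k-b_k/d)\leq-y\Big)\leq e^{-y^2/(2n)}.
\ee

\begin{lem}\label{displem}
For every $\nu\geq 0$, we have $P(Y_n\leq m_n,\ \Sigma_n\geq\nu)\leq e^{-(\kappa_\nu-o(1))a_n}$.
\end{lem}

\begin{proof}
By Theorem \ref{rangethm} it suffices to show that $P(Y_n\leq m_n,\ |\cR_n|>r_n)$ is negligible. Let $\sigma_1=0$, and let $\sigma_{i+1}$ be the first time $k\geq\sigma_i+2M$ at which the walk is at a new site. These times are finite because $X_k\cdot e_2$ is a lazy simple random walk. Call trial $i$ successful if $\delta_{X_{\sigma_i}}\geq\delta$ and the walk makes a clearing move at time $\sigma_i$. Under $P$, the stack at a new site is independent of the past path and of the stacks visited before. So the trials succeed independently, each with probability $\Pv(\delta_0\geq\delta)(2d)^{-2M}>0$.

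At most $2M$ new sites are found during $[\sigma_i,\sigma_{i+1})$. If $|\cR_n|>r_n$, then at least $\lfloor r_n/2M\rfloor$ trials are completed before time $n$. Outside an event of probability $e^{-cr_n}$ we then have $\sum_{k<n}b_k\geq cr_n$. Since $m_n=o(r_n)$, \eqref{azuma} bounds the probability in question by $e^{-cr_n}+e^{-cr_n^2/n}$, which is negligible.
\end{proof}

\subsection{Regeneration structure}
Let $\cN=\{Y_k\geq 0\text{ for all }k\}$. Lemma \ref{displem} with $\nu=0$ and the Borel--Cantelli lemma show that $Y_n\ra\infty$ a.s. In particular, $P(\inf_iY_i\geq-k)>0$ for some $k$. Steer the walk straight from $0$ to $ke_1$. This removes the cookies at $2k$ sites and touches no others. Any continuation is then at least $2^{-2kM}$ times as likely as it is for a walk started at $ke_1$ in the untouched environment. Hence $P(\cN)>0$.

When the walk first reaches a level, the cookies at and beyond that level are untouched and independent of its past. The construction of Sznitman and Zerner \cite[Theorem 1.4 and Corollary 1.5]{SZ} therefore applies, as it does in \cite[Section 3]{BR} and \cite{MPRV}. We recall what it gives. Let $S_1=\inf\{k:Y_k=1\}$ and
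\[
R_i=\inf\{k>S_i:Y_k<Y_{S_i}\},\qquad S_{i+1}=\inf\Big\{k>R_i:Y_k>\max_{l\leq R_i}Y_l\Big\}.
\]
Then $i_*=\min\{i:R_i=\infty\}$ is geometric with parameter $P(\cN)$, and $\tau_1=S_{i_*}$. All the $\tau_k$ are finite. The pairs $(\tau_{k+1}-\tau_k,\,Y_{\tau_{k+1}}-Y_{\tau_k})$, $k\geq 1$, are i.i.d.\ and independent of $(\tau_1,Y_{\tau_1})$. Their common law is that of $(\tau_1,Y_{\tau_1})$ under $P(\cdot\mid\cN)$.

\begin{lem}\label{backlem}
$P(\tau_1=n,\ Y_n>m_n)$ is negligible.
\end{lem}

\begin{proof}
Let $i_n=\lceil L^{d-1}(\log n)^2\rceil$. Then $P(i_*>i_n)$ is negligible. For $i<i_*$,
\[
Y_{S_{i+1}}-Y_{S_i}=\max_{S_i\leq l\leq R_i}Y_l-Y_{R_i}.
\]
Suppose that $\tau_1=n$, $Y_n>m_n$ and $i_*\leq i_n$. Summing the last identity, we find a union $T\subset\{0,\ldots,n-1\}$ of at most $i_n$ intervals with $\sum_{k\in T}(Y_{k+1}-Y_k)=1-Y_n\leq 1-m_n$. Since $b_k\geq 0$, a union bound and \eqref{azuma} show that this has probability at most $(n+1)^{2i_n}e^{-(m_n-1)^2/(2n)}$. This is negligible because $m_n^2/n=L^{d-1}(\log n)^4$.
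\end{proof}

\begin{proof}[Proof of Theorem \ref{regthm}]
Lemmas \ref{displem} and \ref{backlem} give $P(\tau_1=n)\leq e^{-(\kappa-o(1))a_n}$. Summing gives the upper bound for $\tau_1$, and dividing by $P(\cN)$ gives it for $\tau_2-\tau_1$.

For the lower bound, steer the walk straight to $He_1$, and then let it stay at $\ell^\infty$-distance less than $H$ from this point for $n$ steps. Next steer it straight to the left to level $0$, and then straight to the right to level $2H$. This is its first visit to level $2H$, so with conditional probability $P(\cN)$ it never goes below that level again. On the event just described, $\cN$ occurs and $\tau_1>n$. By Lemma \ref{traplem} and $H=o(a_n)$,
\[
P(\cN,\ \tau_1>n)\geq e^{-(\kappa+o(1))a_n}.
\]
This gives both lower bounds.
\end{proof}

In particular $E[\tau_2-\tau_1]<\infty$. The last $d-1$ coordinates of the walk are martingales, so the strong law of large numbers gives \eqref{LLN} with
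\[
v_0=\bar y/\bar\tau,\qquad\text{where}\quad\bar y=E[Y_{\tau_2}-Y_{\tau_1}],\quad\bar\tau=E[\tau_2-\tau_1].
\]
We will also use that
\be\label{Ytail}
P(Y_{\tau_1}>n)\ \text{ and }\ P(Y_{\tau_2}-Y_{\tau_1}>n)\ \text{ are negligible.}
\ee
Indeed, fix $B>1$. For large $n$ we have $m_k<n$ for all $k\leq Bn$. So $Y_{\tau_1}>n$ implies that either $\tau_1>Bn$, or $\tau_1=k$ and $Y_k>m_k$ for some $k>n$. Since $B$ is arbitrary, \eqref{Ytail} follows from Theorem \ref{regthm} and Lemma \ref{backlem}.

\section{Slowdowns}\label{slowsec}

We need an upper bound for sums of variables with stretched exponential tails. Results of this type go back to Nagaev \cite{N}, and we include the usual truncation proof.

\begin{lem}\label{sumlem}
Let $\xi_1,\xi_2,\ldots$ be independent and non-negative, with $\xi_2,\xi_3,\ldots$ identically distributed with mean $\bar\xi$. Suppose that for some $c>0$ and $i=1,2$ we have $P(\xi_i>y)\leq e^{-(c-o(1))a_y}$ as $y\ra\infty$. Then for $\rho>0$ and $x>\rho\bar\xi$,
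\[
\limsup_{n\ra\infty}\frac1{a_n}\log P\Big(\sum_{i\leq\rho n}\xi_i\geq xn\Big)\leq-c\,(x-\rho\bar\xi)^\gamma.
\]
\end{lem}

\begin{proof}
Let $0<c'<c$, $y=(x-\rho\bar\xi)n$ and $\vartheta=c'a_y/y$. Since $a_r/r$ decreases for $r\geq 3$, we have $\vartheta(\xi_i\wedge y)\leq c'a_{\xi_i\vee 3}$. From $e^r\leq 1+r+r^2e^r$ for $r\geq 0$ and the tail bound, we get
\[
E[e^{\vartheta(\xi_i\wedge y)}]\leq\exp(\vartheta E[\xi_i]+C\vartheta^2).
\]
Treating separately the event that some $\xi_i$ exceeds $y$, we bound the probability by
\[
\rho n\,e^{-(c-o(1))a_y}+\exp(-\vartheta y+C\vartheta+Cn\vartheta^2).
\]
Here $\vartheta y=c'a_y\sim c'(x-\rho\bar\xi)^\gamma a_n$ and $n\vartheta^2=o(a_n)$. Let $c'\uparrow c$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{slowthm} and \ref{LDPthm}]
It is enough to prove the averaged upper bounds and the quenched lower bounds. Indeed, quenched lower bounds imply averaged ones by integration. Conversely, for any events $A_n$, Markov's inequality and the Borel--Cantelli lemma show that a.s.\ $P_\w(A_n)\leq n^2P(A_n)$ for large $n$. By monotonicity, the upper bounds below require only countably many sequences of events.

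\emph{Upper bounds.} Let $0\leq v<v_0$. Choose $\rho$ with $v/\bar y<\rho<1/\bar\tau$, and let $k=\lfloor\rho n\rfloor$. Then
\[
P(Y_n\leq vn)\leq P(\tau_k\geq n)+P(Y_{\tau_k}\leq vn).
\]
The second term is a lower deviation for a sum of independent non-negative variables, so it is exponentially small in $n$. By Theorem \ref{regthm} and Lemma \ref{sumlem}, the first term is at most $\exp\{-(\kappa(1-\rho\bar\tau)^\gamma-o(1))a_n\}$. Letting $\rho\downarrow v/\bar y$ proves the upper bound in \eqref{slow}. The case $v=0$ gives the upper bound in \eqref{return}.

If $v>v_0$, choose instead $1/\bar\tau<\rho<v/\bar y$. Then
\[
P(Y_n\geq vn)\leq P(\tau_k\leq n)+P(Y_{\tau_k}\geq vn).
\]
The first term is exponentially small, and the second is negligible by \eqref{Ytail} and Lemma \ref{sumlem}. By the Azuma--Hoeffding inequality, for each $\e>0$ the events $\{Y_n\leq-\e n\}$ and $\{|X_n\cdot e_i|\geq\e n\}$, $i\geq 2$, are exponentially unlikely. So the probability that $X_n/n$ is at distance at least $\e$ from the segment $\Pi=[0,v_0]e_1$ is negligible.

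Now let $B$ be closed. If $B\cap\Pi=\emptyset$, then $P(X_n/n\in B)$ is negligible. Otherwise let $v_*e_1$ be the rightmost point of $B\cap\Pi$. We may assume that $v_*<v_0$. For $v\in(v_*,v_0)$ the set $B\cap\{x_1\geq v\}$ is at positive distance from $\Pi$. Hence $P(X_n/n\in B)$ is at most $P(Y_n\leq vn)$ plus a negligible term. Letting $v\downarrow v_*$ gives the upper bound in Theorem \ref{LDPthm}.

\emph{Lower bounds.} Fix $\w$ for which Lemma \ref{traplem} holds and \eqref{LLN} holds $P_\w$-a.s. Let $v\in[0,v_0)$, $\e>0$ and $k=\lfloor nv/v_0\rfloor$. With $P_\w$-probability tending to one, $|X_k-nve_1|<\e n/2$. Applying Lemma \ref{traplem} at time $k$, with $n-k$ in place of $n$, gives
\[
\liminf_{n\ra\infty}\frac1{a_n}\log P_\w(|X_n/n-ve_1|<\e)\geq-\kappa(1-v/v_0)^\gamma.
\]
For $v=v_0$ this holds by \eqref{LLN}. This proves the lower bound in Theorem \ref{LDPthm}, and with it the lower bound in \eqref{slow} for $v>0$.

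It remains to treat $v=0$ and \eqref{return}. Let the walk stay in $\{\|x\|_\infty<H\}$ until time $n-(2M+1)dH$. Then steer it to the origin along a shortest path, and let it alternate between $0$ and $e_2$ until time $n$. By Lemma \ref{traplem}, this has $P_\w$-probability at least $e^{-(\kappa+o(1))a_n-CH}$. On this event $Y_n=0$, and $X_n=0$ if $n$ is even. Since $H=o(a_n)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shapethm}]
Lemma \ref{displem} gives $P(Y_n\leq 0,\ \Sigma_n\geq\nu)\leq e^{-(\kappa_\nu-o(1))a_n}$, and as above the same bound holds under $P_\w$ for a.e.\ $\w$. By Theorem \ref{slowthm}, each of the conditioning events has probability $e^{-(\kappa+o(1))a_n}$ under either law. Since $\kappa_\nu>\kappa$, the theorem follows.
\end{proof}

\end{document}
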